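\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{conj1}{Conjecture 1}
\newcommand{\GZip}{G\text{-}\mathtt{Zip}^{\mu}}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Vcal}{\mathcal V}
\newcommand{\Pcal}{\mathcal P}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\orb}{\mathfrak o}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\zip}{\mathrm{zip}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\val}{val}
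\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{The cone conjecture for mod $p$ automorphic forms on Shimura varieties of abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the cone conjecture of Goldring--Koskivirta for all Shimura varieties of abelian type, at all places of hyperspecial level: up to positive multiples, the weights of mod $p$ automorphic forms are those which occur on the stack of $G$-zips. There is no restriction on $p$ or on the degree of the place. We also show that the extension of the conjecture to general schemes over the stack of $G$-zips is false.
\end{abstract}

\section*{Introduction}

Let $(\mathbf G,\mathbf X)$ be a Shimura datum of abelian type, and let $K=K_pK^p$ be a sufficiently small level with $K_p$ hyperspecial. Choose a place of the reflex field above $p$, and let $S_K$ be the geometric special fiber of the integral canonical model. There is a smooth surjection $\zeta\colon S_K\to\GZip$ to the stack of $G$-zips, and the automorphic vector bundles $\Vcal_I(\lambda)$ are pulled back along $\zeta$. Let $C_K(\overline\FF_p)$ and $C_\zip$ be the sets of weights $\lambda$ for which $\Vcal_I(\lambda)$ has a nonzero section on $S_K$ and on $\GZip$ respectively. If $\mathbf G^\ad$ has factors $\PGL_{2,\QQ}$, sections on $S_K$ are, as usual, required to be holomorphic at the cusps of the corresponding modular curves. Write $\langle C\rangle$ for the set of weights with a positive multiple in $C$. For data of Hodge type, Goldring and Koskivirta proposed the following (\cite{GK18}, \cite[Conjecture 1]{GK22}).

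\begin{conj1}
The cones $\langle C_K(\overline\FF_p)\rangle$ and $\langle C_\zip\rangle$ coincide.
\end{conj1}

The inclusion $C_\zip\subset C_K(\overline\FF_p)$ is clear, so this is a vanishing statement. It was proved for Hilbert modular varieties by Diamond--Kassaei \cite{DK} and in \cite{GK18}. The latter paper also treats Siegel threefolds and Picard surfaces at split primes. The main theorem of \cite{GK22} covers $\mathrm{GSp}(6)$ for $p\geq5$, and $\mathrm{GU}(r,s)$ for $r+s\leq4$ apart from $\mathrm{GU}(2,2)$ at inert primes. Koskivirta later treated unitary groups in two variables, and then all Siegel varieties \cite{Kos} by restricting forms to a Hilbert modular subvariety at a split prime. Our first result settles the conjecture.

\begin{thm1}[\S\ref{sec-deduce}]
Conjecture 1 holds for every Shimura datum of abelian type, every prime $p$ at which the level is hyperspecial, and every place above $p$.
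\end{thm1}

The results of \cite{GK22} are proved for any scheme $S$ with a map $\zeta\colon S\to\GZip$ satisfying \cite[Assumption 2.2.1]{GK22}. This asks that $\zeta$ be smooth, that it be surjective on each connected component, and that regular functions on the closed flag strata of length one be locally constant. In \cite[Conjecture 2.2.2]{GK22} it is predicted that the cone $C_S$ of weights of sections on such an $S$ always satisfies $\langle C_S\rangle=\langle C_\zip\rangle$. Our second result shows that Theorem 1 does not extend to this setting.

\begin{thm2}[\S\ref{sec-counter}]
There is a connected scheme $S$ satisfying \cite[Assumption 2.2.1]{GK22} with $\langle C_S\rangle\neq\langle C_\zip\rangle$ in each of the following cases.
\begin{enumerate}
\item[\rm(a)] $G=\SL_3$ and $\mu$ is regular. Here $S$ can be taken to be a smooth projective threefold.
\item[\rm(b)] $p\geq3$, $G=\Res_{\FF_{p^2}/\FF_p}\SL_3$, and $\mu$ has types $(1,2)$ and $(2,1)$ in the two factors. Here the adjoint zip datum is that of a unitary Shimura variety.
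\end{enumerate}
\end{thm2}

By (b), a proof of Theorem 1 must use more than these properties of $\zeta$. We use $p$-power isogenies to prove a maximum principle on the $\mu$-ordinary Igusa variety (Theorem \ref{thm-max}). In its simplest form, it says that a nonzero function on the $\mu$-ordinary locus cannot vanish along an Ekedahl--Oort stratum of codimension one. The proof has two steps. Complete curves inside isogeny classes propagate vanishing from the divisor of one simple root to the divisors of its Galois conjugates. Hecke operators at $p$ then produce a function with more zeros than poles.

Several ingredients come from earlier work. Passing from a form to a section on $\GZip$ through its values at ordinary points is the idea of \cite{Kos}. In the non-split case we must first take an extremal component of these values. The norm that we use is that of \cite{GIK}, and the arcs of \S\ref{sec-arcs} are a variant of those of Imai--Koskivirta \cite{IK}. Our isogeny curves generalize the projective lines of Tian--Xiao \cite{TX}, used for the same purpose in \cite{DK}, and the Fermat curves of Vollaard \cite{Vol}. Changing the signature by an isogeny is a device of \cite{TX,XZ}. The limit taken in \S\ref{sec-poisson} is modeled on Fatou's theorem for Poisson integrals.

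\section{$G$-zips and Shimura varieties}

\subsection{Notation}

Put $k=\overline\FF_p$. Let $\Omega$ be the completed algebraic closure of a field of Laurent series over $k$, with valuation $\val$, valuation ring $R$ and maximal ideal $\mathfrak m$. We write $W(\cdot)$ for Witt vectors, $\sigma$ for Frobenius, and $\varphi$ for the Frobenius homomorphism of an $\FF_p$-group. The sign conventions are those of \cite{GK22}.

\begin{itemize}
\item $G$ is a reductive group over $\ZZ_p$, or its special fiber, with a Borel pair $(B,T)$. The positive roots are those of the opposite Borel $B^+$, and $\Delta$ is the set of simple roots. We fix a $\sigma$-stable pinning $(u_{\pm\beta})_{\beta\in\Delta}$.
\item $\mu\in X_*(T)$ is dominant, $L$ is its centralizer, and $I\subset\Delta$ is the set of simple roots of $L$. Put $P=LB$ and $Q=\varphi(LB^+)$.
\item $E\subset P\times Q$ is the group of pairs whose Levi components correspond under $\varphi$. It acts on $G$ by $(x,y)\cdot g=xgy^{-1}$, and $\GZip=[E\backslash G]$.
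\item A representation of $L$ is viewed as one of $E$ through the first projection. The bundle $\Vcal_I(\lambda)$ is attached to $V_I(\lambda)=\mathrm{Ind}_B^P(\lambda)$. The ring $\bigoplus_{n\geq0}V_I(n\lambda)$ is a domain.
\item $J$ is the standard Levi subgroup with simple roots $\bigcap_i\sigma^i(I)$, and $\Sigma=\sigma(\Delta\setminus I)$.
\end{itemize}

\subsection{Strata of codimension one}\label{sec-arcs}

For $\alpha\in\Delta$, let $n_\alpha(a)$ be the image of $\left(\begin{smallmatrix}a&-1\\1&0\end{smallmatrix}\right)$ under the map $\SL_2\to G$ attached to $\alpha$. By \cite{PWZ} (see \cite[Theorem 1.2.1 and \S1.4.4]{GK22}), there are finitely many $E$-orbits, and the orbit of $1$ is open. The stabilizer of $1$ is a finite group scheme with group of points $J(\FF_p)$. The orbits of codimension one are the $Z_\alpha=E\cdot n_\alpha(0)$ for $\alpha\in\Sigma$.

Fix $\alpha\in\Sigma$. Put $\alpha_i=\sigma^i\alpha$, and let $l\geq0$ be minimal with $\alpha_l\notin I$. Define
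\[
u(z)=u_{-\alpha_0}(z)\,u_{-\alpha_1}(z^p)\cdots u_{-\alpha_{l-1}}(z^{p^{l-1}})\in L .
\]
A \emph{parameter} is a pair $(a,t)$ with $0\neq a\in\mathfrak m$, $t\in T(\Omega)$ and $t\varphi(t)^{-1}=\alpha^\vee(a)$. Given a parameter, we always write $z=\alpha(t)/a$, and we set
\[
\gamma(a,t)=\Bigl(t\,u(z)\,u_{-\alpha_l}(z^{p^l}),\ u_\alpha(1/a)\,\varphi(t\,u(z))\Bigr)\in E(\Omega).
\]
Since $u(z)u_{-\alpha_l}(z^{p^l})=u_{-\alpha}(z)\varphi(u(z))$, we have
\begin{equation}\label{eq-gamma}
\gamma(a,t)\cdot1=u_{-\alpha}(1/a)\,\alpha^\vee(a)\,u_\alpha(-1/a)=n_\alpha(a).
\end{equation}
For $\nu\in X^*(T)$, the equation defining $t$ gives
\begin{equation}\label{eq-delta}
\val\nu(t)=\langle\nu,\delta_\alpha\rangle\val(a),\qquad
\delta_\alpha=(1-p\sigma)^{-1}\alpha^\vee=-\sum_{i\geq1}p^{-i}\alpha_{-i}^\vee .
\end{equation}

\begin{lemma}\label{lem-zip}
Let $V$ be a representation of $L$ and let $w\in V$ be fixed by the stabilizer of $1$. The section $e\cdot1\mapsto ew$ over the open orbit is regular along $Z_\alpha$ if $t\,u(z)w\in V\otimes R$ for some parameter. It vanishes along $Z_\alpha$ if $t\,u(z)w\in V\otimes\mathfrak m$.
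\end{lemma}

\begin{proof}
For $w\neq0$, the leading term of the section along $Z_\alpha$ vanishes nowhere, because $Z_\alpha$ is an orbit. So the sign of its order can be read on the arc \eqref{eq-gamma}.
\end{proof}

\subsection{Shimura varieties}\label{sec-shimura}

We write $S=S_K$. The cocharacter $\mu$ is now minuscule. For data of abelian type, $G$ denotes the model of the cuspidal quotient $\mathbf G^c$, which equals $\mathbf G$ in the Hodge-type case. We list the results that we use.

\begin{itemize}
\item[(S1)] The map $\zeta$ is smooth, surjective, invariant under prime-to-$p$ Hecke correspondences, and functorial in the datum (\cite{Zha,IKY}, and \cite{MY} for all $p$). These correspondences permute the connected components transitively, and the map to the adjoint Shimura variety is finite \'etale (\cite{Kis,KM,Mad}).
\end{itemize}
Put $\widetilde S=S\times_{\GZip}G$. It is an $E$-torsor over $S$ with a smooth equivariant map $\pi\colon\widetilde S\to G$. The smooth scheme $\Ig_1=\pi^{-1}(1)$ is finite over the $\mu$-ordinary locus $S^\ord$. The remaining results are needed only under the following assumption.

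\begin{assumption}\label{assume}
The datum is of Hodge type, and $\mathbf G^\ad$ is $\QQ$-simple and different from $\PGL_2$. If its Dynkin type is $A_{2n}$, the datum is of PEL type and unramified at $p$.
\end{assumption}

Put $b_0=(\sigma\mu)(p)^{-1}$. A \emph{shtuka of type $\mu$} over a perfect ring $A$ is a $G$-torsor on $W(A)$ with a Frobenius over $W(A)[1/p]$ which is locally of the form $hb_0\sigma$, with $h\in G(W(A))$. The changes of trivialization preserving this form are the $x\in G(W(A))$ with $\bar x\in P(A)$, where a bar denotes reduction modulo $p$. They act by
\[
x*h=x\,h\,x'^{-1},\qquad x'=\sigma\bigl(\mu(p)^{-1}x\mu(p)\bigr).
\]
The map $e\colon x\mapsto(\bar x,\bar x')$ is onto $E(A)$ for $A=k,R,\Omega$. The $G$-zip of the shtuka is $\bar h$.

\begin{itemize}
\item[(S2)] The Dieudonn\'e crystal with its tensors gives a shtuka of type $\mu$ on the perfection of $S$, whose $G$-zip is $\zeta$ (\cite{XZ,IKY,MY}).
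\item[(S3)] Let $x$ be a point of $S$ with values in a perfect scheme. A shtuka of type $\mu$, together with an isomorphism between its isocrystal and that of $x$, is the shtuka of a new point of $S$. This construction is compatible with base change and composition, and returns $x$ if the isomorphism is integral. This is the fiber product formula for the Igusa stack, restricted to perfect schemes (\cite{DHKZ}).
\item[(S4)] The scheme $\Ig$ of trivializations with $h=1$ is a pro-\'etale $J(\ZZ_p)$-torsor over the perfection of $S^\ord$. By (S3), the group $J(\QQ_p)$ acts on it on the right. The stabilizer of each connected component is the kernel of $J(\QQ_p)\to G(\QQ_p)^{\rm ab}$ (\cite[Theorem B]{KS}, which allows $p=2$).
\item[(S5)] $S$ is open in a projective scheme, with complement of codimension at least $2$ (the minimal compactification of \cite{Mad}).
\end{itemize}
The quotient of $\Ig$ by the kernel of $J(\ZZ_p)\to J(\FF_p)$ is the perfection of $\Ig_1$.

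\section{The cone conjecture}

\subsection{A maximum principle}

\begin{definition}
Let $\alpha\in\Sigma$. An \emph{$\alpha$-arc} is a triple $(y,a,t)$, where $y\in\Ig_1(\Omega)$ and $(a,t)$ is a parameter, such that $\gamma(a,t)y\in\widetilde S(R)$. A polynomial $F\in\Ocal(\Ig_1)[z]$ is \emph{$\alpha$-small} if there is an $\epsilon>0$ such that
\[
\val F(y,\alpha(t)/a)\geq\epsilon\val(a)\quad\text{for all $\alpha$-arcs }(y,a,t).
\]
\end{definition}

\begin{theorem}\label{thm-max}
Under Assumption \ref{assume}, every $\alpha$-small polynomial is zero.
\end{theorem}

\subsection{Proof of Theorem 1}\label{sec-deduce}

We first treat the case where Assumption \ref{assume} holds. Put $V=V_I(\lambda)$. A nonzero form of weight $\lambda$ is an $E$-equivariant map $f\colon\widetilde S\to V$, and its restriction to $\Ig_1$ is nonzero. Consider the rational cocharacter
\[
\eta=\sum_{j\geq0}p^{-j}\sigma^{-j}\mu .
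\]
It is central in $J$. Decompose $f|_{\Ig_1}$ according to the weights of $\eta$ on $V$, and let $f_0$ be the nonzero component of lowest weight. The map $f_0$ is $J(\FF_p)$-equivariant.

\begin{lemma}\label{lem-lowest}
For $y\in\Ig_1(k)$, $\alpha\in\Sigma$ and any parameter, one has $t\,u(z)f_0(y)\in V\otimes R$.
\end{lemma}

\begin{proof}
Let $\theta$ be a linear form on $V$ which factors through a weight space $V_\nu$. We have $\langle\alpha,\eta\rangle>0$, and $\langle\alpha_{i+1},\eta\rangle=p\langle\alpha_i,\eta\rangle$ whenever $\alpha_i\in I$. Hence conjugating $u(z)$ by $\eta$ only rescales $z$. It follows that if $v\in V$ has $\eta$-weight $j$, then $\theta(u(z)v)$ is zero or a monomial in $z$ of degree $(j-\langle\nu,\eta\rangle)/\langle\alpha,\eta\rangle$.

We may assume that $\theta(u(z)f_0)\neq0$. It is then the term of lowest degree in $\theta(u(z)f)$, so
\[
\theta(u(z)f(y))=z^iF(y,z),\qquad\theta(u(z)f_0(y))=z^iF(y,0)
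\]
for some $i\geq0$ and some nonzero $F\in\Ocal(\Ig_1)[z]$. By \eqref{eq-delta}, there is a constant $c$ such that $\val(\nu(t)z^i)=c\val(a)$ for all parameters. On an $\alpha$-arc, the quantity $\nu(t)z^iF(y,z)=\theta(f(\gamma(a,t)y))$ lies in $R$. If $c<0$, then $F$ is $\alpha$-small, contrary to Theorem \ref{thm-max}. Thus $c\geq0$, and $\theta(t\,u(z)f_0(y))=\nu(t)z^iF(y,0)$ lies in $R$ for $y\in\Ig_1(k)$.
\end{proof}

Choose $y\in\Ig_1(k)$ with $f_0(y)\neq0$, and put
\[
w=\prod_{j\in J(\FF_p)}f_0(jy)^{p^n}\ \in\ V_I(N\lambda),\qquad N=p^n|J(\FF_p)| .
\]
This vector is nonzero and fixed by $J(\FF_p)$. For $n$ large it is also fixed by the infinitesimal part of the stabilizer of $1$. By Lemmas \ref{lem-zip} and \ref{lem-lowest}, it defines a section on $\GZip$. Hence $N\lambda\in C_\zip$.

We now reduce the general case to this one. The statement of Theorem 1, taken for all $K^p$, is equivalent for $\mathbf G$ and for $\mathbf G^\ad$. Indeed, characters of $G$ give torsion line bundles on $\GZip$, so we may assume that $\lambda$ is trivial on the center. View forms as sections of line bundles on flag spaces. By (S1), Hecke translation, pullback and norm show that the two Shimura varieties have the same saturated cone of such weights. The same holds for the two zip stacks. One direction is pullback. For the other, a section is a function on $G$ invariant under the identity component of the center, and a finite product of its central translates descends to $G^\ad$.

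By the K\"unneth formula, we may then assume that $\mathbf G^\ad$ is $\QQ$-simple. For $\PGL_2$ the statement is that modular forms have nonnegative weight. Any other simple adjoint datum of abelian type comes from a datum of Hodge type unramified at $p$ (\cite[Lemma 3.4.13]{Kis}), and in type $A_{2n}$ from an unramified unitary PEL datum. This proves Theorem 1.\qed

\subsection{Strategy for Theorem \ref{thm-max}}\label{sec-strategy}

Let $\orb$ be the $\sigma$-orbit of $\alpha\in\Sigma$, and put $m=|\orb|$ and $r=|\orb\cap\Sigma|$. Let $H$ be the standard Levi subgroup with simple roots $\orb$, so that $H\cap J=T$. Let $d$ be the number of components of its Dynkin diagram. There are two cases.
\begin{itemize}
\item \emph{Type $A_1$}: $m=d$, and distinct roots of $\orb$ are orthogonal.
\item \emph{Type $A_2$}: $m=2d$, and $\alpha_i$ is adjacent to $\alpha_{i+d}$. This happens only for the two middle roots of a unitary group of type $A_{2n}$ at an inert place.
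\end{itemize}
We say that $\mu$ is \emph{adapted} to $\alpha$ if $l\geq m-d$. This is automatic in type $A_1$.

Let $E_H$ be the zip group of $(H,\mu)$, and put
\[
Y=[E_H\backslash\pi^{-1}(H)]=S\times_{\GZip}H\text{-}\mathtt{Zip}^\mu .
\]
This algebraic space is smooth over $H\text{-}\mathtt{Zip}^\mu$. Its open stratum $Y^\ord$ is the quotient of $\Ig_1$ by a finite group scheme with group of points $T(\FF_p)$. We call $Y\setminus Y^\ord$ the \emph{boundary}. Theorem \ref{thm-max} follows at once from the next three propositions, which are proved in \S\ref{sec-proofs} under Assumption \ref{assume}.

\begin{proposition}\label{prop-adapt}
If there is a nonzero $\alpha$-small polynomial, then there is one on a Shimura variety satisfying Assumption \ref{assume} whose cocharacter is adapted to $\alpha$.
\end{proposition}

\begin{proposition}\label{prop-curves}
If $\mu$ is adapted to $\alpha$ and there is a nonzero $\alpha$-small polynomial, then there is a nonzero regular function on $Y$ which vanishes on the boundary.
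\end{proposition}

\begin{proposition}\label{prop-poisson}
A regular function on $Y$ which vanishes on the boundary is zero.
\end{proposition}

\section{General schemes over $\GZip$}\label{sec-counter}

In this section we prove Theorem 2. Let $U_Q$ be the unipotent radical of $Q$, and let $x\in L$ act on $G/U_Q$ by $g\mapsto xg\varphi(x)^{-1}$. The stack $\Mcal=[L\backslash(G/U_Q)]$ classifies $G$-zips with a splitting of the Hodge filtration. It is smooth and surjective over $\GZip$. In both cases we show that $G/U_Q$ is the stable and the semistable locus of an affine $L$-variety with only constant invariants. Then $\Mcal$ is proper, with projective coarse space.

To pass from $\Mcal$ to a scheme, let $V$ be a faithful representation of $L$. For $N$ large, $L$ acts freely on an open subset of $\PP=\PP((1\oplus V)^N)$ whose complement has codimension at least $4$. The associated projective bundle over $\Mcal$ has a projective coarse space $\overline M$. The free locus gives an open subscheme $M\subset\overline M$, smooth and surjective over $\Mcal$.

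\subsection{The case $G=\SL_3$}

Here $L=T$. By taking the first column and the wedge product of the first two columns, we identify $G/U_Q$ with the locus $v\neq0$, $v^*\neq0$ in the quadric $\{(v,v^*):v^*(v)=0\}$. In the basis of fundamental weights, the coordinates of $v$ have weights
\[
(1-p,0),\qquad(-1-p,1),\qquad(-p,-1).
\]
The weights of $v^*$ are obtained by exchanging the two entries. All six lie in the half-plane $x+y<0$. Those of $v$ satisfy $x<y$, and those of $v^*$ satisfy $x>y$. So $G/U_Q$ is the stable and the semistable locus for the character $(-1,-1)$.

Following Kresch--Vistoli \cite{KV}, let $S$ be the intersection of $\dim\PP$ general very ample divisors on $\overline M$. It is a connected smooth projective threefold contained in $M$, and it meets every fiber of $\overline M$ over the coarse space of $\Mcal$. By Bertini's theorem, it is transverse to the preimage of each zip stratum. The $E$-orbits are the Bruhat cells $BwB^+$, and the orbit maps are smooth. Hence $S\to\GZip$ is smooth and surjective.

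The second coordinate of $v$ is a nonzero section on $S$ of weight $\lambda=(-1-p,1)$. If $\beta$ is the second simple root, then $\langle\lambda,\delta_\beta\rangle<0$. By Lemma \ref{lem-zip} applied to the inverse, any nonzero section of weight $n\lambda$ on the open orbit, with $n>0$, has a pole along $Z_\beta$. Thus $\lambda\notin\langle C_\zip\rangle$.

\subsection{The case $G=\Res_{\FF_{p^2}/\FF_p}\SL_3$}

Here $L=\GL(X_0)\times\GL(X_1)$ with $\dim X_i=2$. The standard representations of the two factors of $G_k$ are $\lambda_0^{-1}\oplus X_0$ and $X_1^\vee\oplus\lambda_1$, where $\lambda_i=\det X_i$. The variety $G/U_Q$ consists of the pairs of surjections inside the vector space of pairs of linear maps
\[
(\phi_i,v_i)\colon X_{1-i}^\vee\oplus\lambda_{1-i}\longrightarrow X_i^{(p)},\qquad i=0,1 .
\]
Scalars act on this space with weights $p+1$ and $p-2$, so the invariants are constant. We apply the Hilbert--Mumford criterion for the character $\lambda_0\lambda_1$. Take a cocharacter with weights $a_1\geq a_2$ on $X_0$ and $b_1\geq b_2$ on $X_1$, and put $a=a_1+a_2$, $b=b_1+b_2$. If a pair of surjections has a limit, then a nonzero row and a nonzero minor give
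\[
pa_2\geq\min(-b_1,b),\qquad pa\geq\min(-b,b_2),
\]
together with the symmetric inequalities. Suppose that $a+b\leq0$ and, by symmetry, that $a\leq b$. If $a=0$, then $b=0$, $pa_1\leq b_1$ and $pb_1\leq a_1$, so the cocharacter is trivial. If $a<0$, the inequalities give successively
\[
b_2\leq pa,\qquad -a_1\leq pb_2,\qquad a_2<pb_2,\qquad -b_1\leq pa_2 .
\]
Then $b>(1-p^2)b_2>-a$, a contradiction. Hence pairs of surjections are stable.

If $(\phi_0,v_0)$ is not surjective, choose a basis in which its second row is zero. The pair then has a limit for $(a_1,a_2,b_1,b_2)=(2,-p^2,p,p)$, and $a+b=2+2p-p^2<0$. So it is unstable, and the same holds if $(\phi_1,v_1)$ is not surjective.

Take $S=M$. Its closed flag strata are open in projective bundles over reduced proper stacks, with complement of codimension at least $2$ in each fiber. Their regular functions are therefore locally constant. Now form
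\[
w=\phi_1\wedge v_1\in X_0\otimes\lambda_0^{-1}\lambda_1^{p},\qquad
w'=\phi_0\wedge w^{(p)}\in X_1\otimes\lambda_1^{p^2}.
\]
Then $v_1\wedge w'^{(p)}$ is a nonzero section on $S$ of weight $\lambda=\lambda_0^{-1}\lambda_1^{p^3+p}$. The characters $\lambda_0^{-1}$ and $\lambda_1^{-1}$ are fundamental weights attached to different $\sigma$-orbits. So $\langle\lambda,\delta_\beta\rangle<0$ for the root $\beta\in\Sigma$ in the first orbit, and $\lambda\notin\langle C_\zip\rangle$ as before.\qed

\section{Proofs}\label{sec-proofs}

We keep Assumption \ref{assume} and the notation of \S\ref{sec-strategy}.

\subsection{Normal forms}

The following lemma applies to $H$ as well as to $G$.

\begin{lemma}\label{lem-normal}
Let $A$ be $k$, $R$ or $\Omega$, and let $h\in G(W(A))$.
\begin{enumerate}
\item[\rm(1)] If the special point of $\bar h$ lies in $Z_\alpha$, then $\bar h\in E(A)\cdot n_\alpha(a)$ for some $a$ in the maximal ideal.
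\item[\rm(2)] If $\bar h=n_\alpha(a)$ with $a$ in the maximal ideal, then $x*h=n_\alpha(\tilde a)$ for some $x\in\ker(e)$ and some lift $\tilde a\in W(A)$ of $a$.
\item[\rm(3)] If $\bar h=1$, then $x*h=1$ for some $x\in\ker(e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A finitely presented $A$-scheme which is flat at some point of its special fiber has an $A$-point. The map $E\times\mathbb A^1\to G$, $(x,a)\mapsto x\cdot n_\alpha(a)$ has one-dimensional fibers, so it is flat. This gives (1).

For (2), suppose that $h\equiv(1+p^iX)n_\alpha(\tilde a)$ modulo $p^{i+1}$, with $i\geq1$. Let $\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$ be the grading of the Lie algebra by $\mu$, and take $X_j\in\mathfrak g_j\otimes A$. Let $x$ be the product of an element of $P(W(A))$ congruent to $1+p^i(X_{-1}+X_0)$ and of $\exp(p^{i+1}\tilde X_1)$, where $\tilde X_1$ lifts $X_1$. Replacing $h$ by $x*h$ and $\tilde a$ by $\tilde a-p^i[c]$ adds to $X$ the element
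\[
X_{-1}+X_0-\mathrm{Ad}(n_\alpha(a))\,\sigma(X_0+X_1)+c\,du_\alpha(1).
\]
This is a homomorphism of vector groups over $A$. If it is surjective on the special fiber, then it is flat there, hence surjective on $A$-points. We can then remove $X$, and (2) follows by passing to the limit.

On the special fiber, put $\tau=s_\alpha\sigma$. By Lang's theorem, the image contains $\mathrm{Lie}(T)$ and the root spaces of every $\tau$-orbit of roots orthogonal to $\mu$. Cut each remaining orbit after every root not orthogonal to $\mu$. This gives strings $\beta,\tau\beta,\dots,\tau^j\beta$. The image contains all the root spaces of a string as soon as it contains one of them. It contains one if $\langle\tau^j\beta,\mu\rangle<0$ or $\langle\tau^{-1}\beta,\mu\rangle>0$. Otherwise $\tau^{-1}\beta$ is negative and $\tau^j\beta$ is positive. The only positive root which is the image of a negative root under $\tau$ is $\alpha$. So the string contains $\alpha$, whose root space is supplied by $c$.

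The proof of (3) is the same with $\tau=\sigma$, for which the last case does not occur.
\end{proof}

\begin{definition}
A point $y\in\Ig(\Omega)$ is \emph{$\alpha$-standard} if its image in $S$ extends to an $R$-point whose shtuka has a trivialization with the following properties. The Frobenius is $b\sigma$ with $b=n_\alpha(\tilde a)b_0$, where $\tilde a\in W(R)$ lifts some $0\neq a\in\mathfrak m$. The Igusa structure is given by an element $g\in H(W(\Omega))$, so that
\begin{equation}\label{eq-standard}
g\,b_0\,\sigma(g)^{-1}=n_\alpha(\tilde a)\,b_0 .
\end{equation}
\end{definition}

For any such $\tilde a$, equation \eqref{eq-standard} has a solution $g\in H(W(\Omega))$, by \eqref{eq-gamma} and Lemma \ref{lem-normal}(3) for $H$. Every integral solution satisfies $e(g)=\gamma(a,t)$ for a unique parameter $(a,t)$. Multiplying $g$ on the right by $T(\ZZ_p)$, we obtain all possible $t$. With Lemma \ref{lem-normal}, this gives two facts.
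\begin{itemize}
\item The $\alpha$-arcs are exactly the triples which come from $\alpha$-standard points.
\item Every $R$-point of $S$ with $\mu$-ordinary generic point and with special point over $Z_\alpha$ underlies an $\alpha$-standard point.
\end{itemize}
Moreover, $\val(a)$ is a fixed positive multiple of the valuation of a local equation of $Z_\alpha$ at this $R$-point.

\begin{lemma}\label{lem-transport}
Let $\mu'$ be dominant and minuscule with $\langle\sigma^{-1}\alpha,\mu'\rangle=1$, and put $b_0'=(\sigma\mu')(p)^{-1}$. Suppose that $b_0'=\xi(p)^{-1}b_0\,\sigma(\xi(p))$ for some $\xi\in X_*(T)$ with $\langle\alpha,\xi\rangle=0$. If $g\in H(W(\Omega))$ solves \eqref{eq-standard}, then $g'=\xi(p)^{-1}g\,\xi(p)$ lies in $H(W(\Omega))$, solves \eqref{eq-standard} for $b_0'$, and has the same parameter $(a,t)$.
\end{lemma}

\begin{proof}
The equation holds because $\xi(p)$ commutes with $n_\alpha(\tilde a)$. Let $g''$ be an integral solution for $b_0'$. The Newton cocharacter of $b_0'$ is regular in $H$, so $g'=g''j$ with $j\in T(\QQ_p)$. By the formula for $\gamma$, both $g$ and $g''$ are congruent modulo $p$ to elements of $B$. They thus lie in the big cell $BB^+$, with torus components in $T(W(\Omega))$ which lift their respective parameters $t$. The elements $g$ and $g'$ have the same torus component. Hence $j\in T(\ZZ_p)$, and the lemma follows.
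\end{proof}

\subsection{Proof of Proposition \ref{prop-adapt}}

We may assume that $\orb$ is of type $A_2$. Then $S$ is a union of components of a moduli space of Kottwitz \cite{Kot}, and we extend the polynomial by zero. At the place corresponding to $\orb$, the Dieudonn\'e module is, after Morita equivalence, a sum of modules $M_i$ of rank $2n+1$, for $i\in\ZZ/2d$. The module $M_{i+d}$ is dual to $M_i$, and $\alpha_i$ is the $n$th simple root of $\GL(M_i)$.

Let $\xi_i$ be the cocharacter with weight $1$ on the middle basis vector of $M_i$, weight $-1$ on that of $M_{i+d}$, and weight $0$ elsewhere. It lies in the lattice $X$ of central cocharacters of $J$, and $\sigma\xi_i=\xi_{i+1}$, $\xi_{i+d}=-\xi_i$. Call $i\in\ZZ/2d$ a \emph{leg} if $\langle\alpha_i,\mu\rangle=1$. If $i$ is a leg, then $\mu+\xi_i$ is another signature, in which this leg has moved to $i+d$. An even number of such moves changes $\mu$ by an element of $(\sigma-1)X$.

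We can move all the legs into any given interval of length $d$. Sliding the interval past one leg changes the parity of the number of moves, so we may take this number to be even. Applying a power of $\sigma$, we then obtain a signature $\mu'\in\mu+(\sigma-1)X$ whose legs lie in $[d,2d-1]$ and include $2d-1$. It is adapted to $\alpha$. Choose $\xi\in X$ with $b_0'=\xi(p)^{-1}b_0\sigma(\xi(p))$. The cocharacter with weights $(1^n,0,(-1)^n)$ on each $M_i$ is $\sigma$-invariant and pairs to $1$ with $\alpha$. Adding a multiple of it, we arrange that $\langle\alpha,\xi\rangle=0$.

Consider the moduli space with the same prime-to-$p$ data and with signature $\mu'$. By Dieudonn\'e theory over perfect rings \cite{Lau}, the construction (S3) also passes between the two moduli spaces: one modifies the abelian scheme by the corresponding $p$-power quasi-isogeny. Modifying by $\xi(p)$ gives a $J(\ZZ_p)$-equivariant isomorphism $\Ig\simeq\Ig'$. The new moduli space is smooth over the Witt vectors and nonempty, so it is a union of Shimura varieties satisfying Assumption \ref{assume}.

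By Lemma \ref{lem-transport}, applied in both directions, the isomorphism matches the $\alpha$-standard points and preserves their parameters. Hence a $p$-power of our polynomial is a nonzero $\alpha$-small polynomial on $\Ig_1'$.\qed

\subsection{Proof of Proposition \ref{prop-curves}}

We work with perfections and with $\QQ$-line bundles, raising sections to a power when necessary.

\subsubsection{Chains of lattices}

Let $\varpi_i$ be the fundamental weight of $H$ attached to $\alpha_i$. Let $V_i$ be the corresponding representation of the simply connected cover of $H^{\rm der}$. It has a basis $e_1,e_2$ or $e_1,e_2,e_3$, ordered by decreasing weight, and $V_{i+d}$ is $V_i$ in type $A_1$ and its dual in type $A_2$. The group $H$ acts on $V_i$ up to scalars. In type $A_2$ it acts linearly, since $V_i$ is a summand of $M_i$. We ignore twists by characters of $H$, which are torsion on $Y$ and orthogonal to the $\delta_\beta$ for $\beta\in\orb$.

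Consider an $H$-shtuka of type $\mu$ over $k$, with Frobenius $b\sigma=h\,\sigma\,\mu(p)^{-1}$. Use $(b\sigma)^{l-i}$ to carry the standard lattice of $V_i$ to a lattice $\Lambda_i$ in $V_l[1/p]$. After rescaling, we have:
\begin{itemize}
\item $\Lambda_{i+1}\subset\Lambda_i$ with colength one if $\alpha_i\notin I$;
\item $\Lambda_{i+1}\supset\Lambda_i$ with colength one if the type is $A_2$ and $\alpha_{i+d}\notin I$;
\item $\Lambda_{i+1}=\Lambda_i$ otherwise.
\end{itemize}
Moreover $\Lambda_{i+d}=\Phi(\Lambda_i)$. In type $A_1$, the map $\Phi$ is a $\sigma^{-d}$-linear automorphism. In type $A_2$, it is duality followed by a $\sigma^{-d}$-linear isomorphism, so it reverses inclusions. Put $q=p^d$.

Since $\mu$ is adapted, the indices $l=i_1<\dots<i_r=m-1$ in $[0,m-1]$ with $\alpha_i\notin I$ all lie in $[m-d,m-1]$. The distinct lattices among $\Lambda_{m-d},\dots,\Lambda_m$ therefore form a chain
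\begin{equation}\label{eq-chain}
A_0\supset A_1\supset\dots\supset A_r=\Phi(A_0)
\end{equation}
with steps of colength one. Conversely, a family of such chains in the same isocrystal, with the same volumes, gives a family of isogenous $H$-shtukas of type $\mu$. By Lemma \ref{lem-normal}(2), every $k$-point of a codimension one stratum of $Y$ comes from an $H$-shtuka. By (S3), a family of chains over a perfect curve through the resulting chain gives a map from the curve to $Y$ through that point.

The spaces $A_j/pA_j$ and the maps between them depend only on the $H$-zip, so they define bundles and maps over the perfection of $Y$. In the standard bases, the map $A_j/pA_j\to A_{j-1}/pA_{j-1}$ is $\varepsilon h_j$. Here $\varepsilon$ is the coordinate projection killing $e_1$. The matrix $h_j$ is a product of Frobenius twists of the components of $\bar h^{-1}$ of indices $i_j+1,\dots,i_{j+1}$, where $i_{r+1}=i_1+d$. In particular $h_1,\dots,h_r$ involve disjoint sets of simple factors of $H$, and they vary independently.

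Put $\omega_j=(A_{j-1}/A_j)^{-1}$ and $\omega=\omega_1\otimes\dots\otimes\omega_r$. The weight of $\omega$ is $-\sum_jp^{l-i_j}\varpi_{i_j}$, which pairs positively with every $\delta_\beta$ for $\beta\in\orb$. By Lemma \ref{lem-zip} for $H$, a power of $\omega$ has a section whose zero locus is the boundary. \emph{It therefore suffices to find a nonzero section of a negative power of $\omega$ on $Y$.}

For $1\leq j\leq r-1$, let $D_j$ be the divisor of the map $pA_{j-1}/pA_j\to A_j/A_{j+1}$, a section of $\omega_j\omega_{j+1}^{-1}$. Evaluating at $1$ and at the $n_\beta(0)$ shows that its support is the boundary divisor attached to $\alpha_{i_j+1}$. Let $D_0$ be the remaining boundary divisor, which is attached to $\alpha$.

At a point of $D_j$ with $j\geq1$, we have $A_{j-1}/A_{j+1}\simeq k^2$. Moving $A_j$ and fixing the rest of \eqref{eq-chain} gives a projective line $C_j$ through any general point of $D_j$. On it, $\omega_j$ has degree $-1$, $\omega_{j+1}$ has degree $1$, and the other $\omega_i$ have degree $0$. Thus, for $1\leq i,j\leq r-1$,
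\begin{equation}\label{eq-cartan}
\omega\cdot C_j=0,\qquad
D_i\cdot C_j=\begin{cases}-2&\text{if }i=j,\\ 1&\text{if }|i-j|=1,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

\subsubsection{From polynomials to sections}

Put $\Pcal=A_1/pA_0$. In type $A_2$ it is attached to the span of $e_2,e_3$ in $V_l$.

\begin{lemma}\label{lem-section}
There are $n\geq0$ and $c>0$, with $n=0$ in type $A_1$, and a section $f$ of $\Sym^n\Pcal\otimes\omega^{-c}$ on $Y$ whose coefficient of $e_2^n$ on $\Ig_1$ is nonzero.
\end{lemma}

\begin{proof}
Let $F$ be a nonzero $\alpha$-small polynomial.

\emph{Step 1: in type $A_1$, we may take $F$ of degree $0$.} In this type $\langle\alpha_i,\delta_\alpha\rangle\leq0$ for all $i$, and so $\val(z)<0$. Let $(y,a,t)$ be an $\alpha$-arc and let $s\in k$. Multiplying $t$ by a suitable $R$-point of a multiple of $\delta_\alpha$, we find a parameter $(a',t')$ with $t'/t\in T(R)$ and $z'=z+s$. The first component of $\gamma(a',t')\gamma(a,t)^{-1}$ is
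\[
(t'/t)\prod_{i=0}^{l}u_{-\alpha_i}\bigl(\alpha_i(t)^{-1}s^{p^i}\bigr),
\]
which is integral. The second component is then integral by \eqref{eq-gamma}. So $(y,a',t')$ is an $\alpha$-arc, and $\val F(y,z+s)\geq\epsilon\val(a)$ for all $s\in k$. By interpolation, the leading coefficient of $F$ is $\alpha$-small.

\emph{Step 2: a section on $Y^\ord$.} The group $T(\FF_p)$ has order prime to $p$ and acts on $\alpha$-arcs by $(y,a,t)\mapsto(t_0y,a,tt_0^{-1})$. Replacing $F$ by a power of an eigencomponent, we may assume that $F(t_0y,\alpha(t_0)^{-1}z)=F(y,z)$. In type $A_2$, the element $u(z)$ fixes $e_3$ and sends $e_2$ to $e_2+z_1e_3$, where $z_1=z^{p^{l-d}}$. After taking a $p$-power we may write $F=\sum_{j=0}^nF_j(y)z_1^j$ with $F_n\neq0$. Put
\[
f(y)=\sum_{j=0}^nF_j(y)\,e_2^je_3^{n-j}.
\]
In type $A_1$ put $f=F$. Choose a rational $c>0$ with $c\langle\omega,\delta_\alpha\rangle\leq\epsilon$, where $\omega$ also denotes the weight of this line bundle. Replace $(F,f,n,c,\epsilon)$ by $(F^N,f^N,Nn,Nc,N\epsilon)$ for a sufficiently divisible $N$. Then $f$ is equivariant for the stabilizer of $1$ in $E_H$, and it defines a section of $\Sym^n\Pcal\otimes\omega^{-c}$ on $Y^\ord$.

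\emph{Step 3: there is no pole along $D_0$.} On an $\alpha$-arc, the coefficient of $e_3^n$ in $f(\gamma(a,t)y)$ is $\nu(t)F(y,z)$, with $\nu=-n\varpi_{l-d}-c\,\omega$. It lies in $R$, because $\langle\nu,\delta_\alpha\rangle\geq-\epsilon$.

Suppose that $f$ has a pole along a component of $D_0$. Its leading term is then nonzero at some point of $\pi^{-1}(n_\alpha(0))$. We may assume that its coefficient of $e_3^n$ is nonzero there. Indeed, in type $A_2$ put
\[
x(s)=\prod_{i=0}^{d-1}u_{-\alpha_i}(s^{p^i})\prod_{i=d}^{l}u_{-\alpha_i-\alpha_{i-d}}(\pm s^{p^i}).
\]
For suitable signs, $n_\alpha(0)^{-1}x(s)n_\alpha(0)$ is the product of $u_\alpha(-s)$ and the image under $\varphi$ of the Levi component of $x(s)$. So $x(s)$ is the first component of an element of $E_H$ fixing $n_\alpha(0)$. It acts by $e_2\mapsto e_2+s^{p^{l-d}}e_3$, and we move the point by $x(s)$ for a general $s$. As $\pi$ is smooth, some $\alpha$-arc specializes to the new point. The coefficient of $e_3^n$ is not integral on this arc, a contradiction.

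\emph{Step 4: there are no other poles.} Let $m_1,\dots,m_{r-1}\geq0$ be minimal such that $f$ has poles bounded by $\sum m_iD_i$, and put $m_0=m_r=0$. If $m_j>0$, then $f$, as a section of $\Sym^n\Pcal\otimes\omega^{-c}(\sum m_iD_i)$, is nonzero on some line $C_j$. The lattice $A_0$ is constant on $C_j$, so $\Sym^n\Pcal\otimes\omega^{-c}$ embeds in a trivial bundle there. By \eqref{eq-cartan}, we get $m_{j-1}+m_{j+1}\geq2m_j$. Taking the first index at which $m_j$ is maximal shows that all the $m_j$ vanish.
\end{proof}

This proves Proposition \ref{prop-curves} in type $A_1$.

\subsubsection{The case of type $A_2$}

Let $\rho\colon A_r/pA_r\to\Pcal$ be induced by the inclusion, so that $\rho=\varepsilon h_1\varepsilon h_2\cdots\varepsilon h_r$. The map $\Phi$ identifies $A_r/pA_r$ with a Frobenius twist of the dual of $A_0/pA_0$, and we write $\perp$ for annihilators. The line $\Pcal^\perp=p\Phi(A_1)/pA_r$ is spanned by $e_3$. Let $Z\subset Y$ be the locus where $\rho(\Pcal^\perp)=0$.

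The condition that $\varepsilon h_j$ kill a given line has codimension $2$ in $h_j$. The condition that it have rank one on a given plane has codimension $1$. Since the $h_j$ are independent,
\begin{equation}\label{eq-codim}
\operatorname{codim}Z\geq2,\qquad\operatorname{codim}\{\rho=0\}\geq3 .
\end{equation}
Let $\widetilde Y$ be the normalization of the space of lines $\ell\subset\Pcal$ which contain $\rho(\Pcal^\perp)$. By \eqref{eq-codim} it is the normalized blow-up of $Z$. Put $\Ncal=\Pcal/\ell$. On $\Ig_1$ the line $\ell$ is spanned by $e_3$. So the section of Lemma \ref{lem-section} has a nonzero image
\[
s\in H^0(\widetilde Y,\Ncal^n\otimes\omega^{-c}).
\]

The map $\rho$ induces a map $\Ncal^{-1/q}\simeq\ell^\perp/\Pcal^\perp\to\Ncal$, that is, a section $\vartheta$ of $\Ncal^{1+1/q}$. It is invertible over $Y^\ord$. Over a point of $Z$, it is the restriction to the diagonal of a sesquilinear form, which is nonzero if $\rho\neq0$. In that case $\vartheta$ has finitely many zeros on the fiber. By \eqref{eq-codim}, no component of $\operatorname{div}(\vartheta)$ is exceptional, so each of them is a component of some $D_j$.

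If $s$ is divisible by $\vartheta^{nq/(q+1)}$, the quotient is a nonzero section of $\omega^{-c}$ and we are done. Otherwise, divide $s$ by the largest possible rational power of $\vartheta$. We obtain a section
\[
s'\in H^0(\widetilde Y,\Ncal^{n'}\otimes\omega^{-c}),\qquad n'>0,
\]
which is nonzero at a general point of some component of $\operatorname{div}(\vartheta)$, contained in $D_j$ say. We show that this is impossible. Write $\ell=U/pA_0$, so that $\Ncal=A_1/U$.

\emph{The case $j\geq2$.} The lattices $A_0$ and $A_1$ are constant on $C_j$. So $C_j$ avoids $Z$, and $\Ncal$ and $\omega$ are trivial on it. Thus $s'$ vanishes nowhere on $C_j$. Since $C_j$ meets $D_{j-1}$, the section $s'$ is nonzero at a general point of a component of $D_{j-1}$. Repeating this, we reach the next case.

\emph{The case $j=1$.} On $C_1$ the image of $\rho$ lies in the line $A_2/pA_0$. Hence $U=A_2$ on the strict transform of $C_1$. There $\Ncal$ has degree $-1$ and $\omega$ has degree $0$, so $s'$ vanishes on it. This is a contradiction.

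\emph{The case $j=0$.} At our point $\vartheta$ vanishes, which means that $U'=\Phi(p^{-1}U)$ is contained in $U$. The point lies on no $D_i$ with $i\geq1$, so $\rho$ is surjective and $A_r\not\subset U$. Hence $U_i=A_i\cap U$ has colength one in $A_i$ for $1\leq i\leq r$, with $U_1=U$ and $U_r=U'$, and $A_i=A_r+U_i$.

Keep the $U_i$ fixed, and let $A_0'$ vary in the projective plane of sublattices of colength one in $p^{-1}U$. We have $U'\subset\Phi(A_0')\subset p^{-1}U'\subset p^{-1}U$. The condition $\Phi(A_0')\subset A_0'$ is therefore the vanishing of a single map of line bundles
\[
\Phi(A_0')/U'\longrightarrow p^{-1}U/A_0' .
\]
So it holds on an irreducible complete curve through $A_0$. Let $C$ be the normalization of this curve. Near the base point put $A_i'=\Phi(A_0')+U_i$ for $1\leq i\leq r$. The lines $A_i'/U_i$ extend over all of $C$, and we obtain a family of chains \eqref{eq-chain}.

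Since $p\Phi(A_1')\subset p\Phi(U)=U'\subset U$, the lift $C\to\widetilde Y$ is given by $\ell=U/pA_0'$. Thus $\Ncal|_C=A_1'/U$ embeds in a trivial bundle, and its degree is at most $0$. On the other hand,
\[
\deg\omega|_C=\deg(p^{-1}U/A_0')+\deg(\Phi(A_0')/U')=(1-q^{-1})\deg(p^{-1}U/A_0')>0 .
\]
So $s'$ vanishes on $C$, a contradiction. This proves Proposition \ref{prop-curves}.\qed

\subsection{Proof of Proposition \ref{prop-poisson}}\label{sec-poisson}

\subsubsection{Hecke operators at $p$}

Enumerate the integers $i$ with $\alpha_i\in\Sigma$ as $\dots<j_{-1}<j_0=0<j_1<\cdots$, so that $j_{n+r}=j_n+m$. Let $\mathcal A$ be the set of points of $\Ig(\Omega)$ which are $\alpha_{j_n}$-standard for some $n$. For such a point put
\[
\hgt(y)=p^{nm/r-j_n}\val(a).
\]
Let $B_J=(B^+\cap J)(\QQ_p)$. Let $\chi\colon B_J\to\mathbb R_{>0}$ be the unramified character with $\chi(\xi(p))=p^{-m\langle\alpha,\xi\rangle/r}$ for $\xi\in X_*(T)^\sigma$.

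\begin{lemma}\label{lem-hecke}
The set $\mathcal A$ is stable under $B_J$, and $\hgt(yj)=\chi(j)\hgt(y)$ for $j\in B_J$.
\end{lemma}

\begin{proof}
After renumbering, we may assume that $y$ is $\alpha$-standard, with data $b,\tilde a,g$. It suffices to treat generators of $B_J$. The case of $T(\ZZ_p)$ is clear.

Let $j\in(B^+\cap J)(\ZZ_p)$ be unipotent. It lies in the unipotent radical $N$ of $HB^+$. The element $x=gjg^{-1}\in N(W(\Omega))$ satisfies $\sigma(x)=b^{-1}xb$. The coordinate ring of $N$ is a sum of $H$-stable modules of finite rank, and conjugation by $b_0^{-1}$ acts on them by nonnegative powers of $p$. Hence the coordinates of $x$ form vectors $X$ with $\sigma(X)=CX$, where $C$ is a matrix over $W(R)$. Now a vector over $\Omega$ satisfying an equation $X^{(p)}=\bar CX+X'$ with $X'$ integral is itself integral, as one sees from its smallest valuation. By induction on the power of $p$, we get $x\in N(W(R))$. Changing the trivialization by $x^{-1}$ preserves $b$ and turns $gj$ into $g$. So $yj$ is $\alpha$-standard with the same $a$.

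Finally let $j=\xi(p)$ with $\xi\in X_*(T)^\sigma$. Put $n=-\langle\alpha,\xi\rangle$ and $i=j_n$. Write $(b\sigma)^i=b^{[i]}\sigma^i$ and $(b_0\sigma)^i=\nu(p)\sigma^i$. By the definition of $j_n$ we have $\langle\alpha_i,\nu\rangle=-n$, so $\xi'=\xi-\nu$ is orthogonal to $\alpha_i$. Modify the shtuka over $R$ by $b^{[i]}\xi'(p)$. Since $b^{[i]}=g\,\nu(p)\,\sigma^i(g)^{-1}$, the elements $b$ and $gj$ become
\[
\xi'(p)^{-1}\sigma^i(b)\,\sigma(\xi'(p))=n_{\alpha_i}(\sigma^i\tilde a)\,b_0
\qquad\text{and}\qquad\xi'(p)^{-1}\sigma^i(g)\,\xi'(p).
\]
The second is integral by Lemma \ref{lem-transport}, applied to the root $\alpha_i$ and the cocharacters $\sigma^i\mu$ and $\mu$. By (S3), the point $yj$ is $\alpha_i$-standard, with $a$ replaced by $a^{p^i}$. Its height is $p^{nm/r}\hgt(y)$.
\end{proof}

\subsubsection{Descent to the Shimura variety}

Suppose that $f$ is a nonzero function on $Y$ which vanishes on the boundary. View it as a $T(\ZZ_p)$-invariant function on $\Ig$, and define
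\[
\psi\colon J(\QQ_p)\to\mathbb R\cup\{\pm\infty\},\qquad\psi(j)=\inf_{y\in\mathcal A}\frac{\val f(yj)}{\hgt(y)} .
\]
By hypothesis $\psi(1)>0$. The function $\psi$ is right invariant under an open subgroup, and $\psi(j'j)=\chi(j')\psi(j)$ for $j'\in B_J$ by Lemma \ref{lem-hecke}. It is bounded below on $J(\ZZ_p)$, because the finitely many translates of $f$ are integral over $\Ocal(S^\ord)$. Extend $\chi$ to a right $J(\ZZ_p)$-invariant function by the Iwasawa decomposition. Then $\psi\geq-C\chi$ for some constant $C\geq0$.

Let $s=\xi(p)$, where $\xi\in X_*(T)^\sigma$ is strictly dominant for $J$. For $\kappa\in J(\ZZ_p)$, the Iwasawa component of $\kappa s^n$ is $\xi'(p)$, where $n\xi-\xi'$ is a sum of simple coroots of $J$. These pair nonpositively with $\alpha$, so $\chi(\kappa s^n)\leq\chi(s)^n$. Therefore
\[
\chi(s)^{-n}\psi(\kappa s^n)\geq-C .
\]
Outside a set of Haar measure zero, $\kappa=j'v$ with $j'\in B_J$ and $v$ in the opposite unipotent radical. As $s^{-n}vs^n$ tends to $1$, we have for large $n$
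\[
\chi(s)^{-n}\psi(\kappa s^n)=\chi(j')\,\psi(s^{-n}vs^n)=\chi(j')\,\psi(1)>0 .
\]
By Fatou's lemma, there is an $n$ with $\int_{J(\ZZ_p)}\psi(\kappa s^n)\,d\kappa>0$.

Choose an open normal subgroup $J'\subset J(\ZZ_p)$ which fixes the function $y\mapsto f(ys^n)$, and put
\[
f^\flat(y)=\prod_{\kappa\in J(\ZZ_p)/J'}f(y\kappa s^n).
\]
This is a function on the perfection of $S^\ord$. The positivity of the integral gives an $\epsilon>0$ such that $\val f^\flat(y)\geq\epsilon\hgt(y)$ for all $y\in\mathcal A$.

We claim that $f^\flat\neq0$. By (S4), the group $J(\QQ_p)$ acts on $\pi_0(\Ig)$ through an abelian quotient which kills the unipotent elements. The group $J(\ZZ_p)$ is generated by $T(\ZZ_p)$ and unipotent elements. Hence all the factors of $f^\flat$ are nonzero on the same nonempty set of components. These components are integral, which proves the claim.

\subsubsection{End of the proof}

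Choose $\xi\in X_*(T)^\sigma$ which is negative on $\orb$ and orthogonal to the other simple roots. Then $s_0=\xi(p)$ is central in $J(\QQ_p)$, and $\chi(s_0)>1$. The functions $f_n(y)=f^\flat(ys_0^n)$ are nonzero functions on the perfection of $S^\ord$. We compute their orders along the divisors over the $Z_\beta$ by means of general transversal arcs, which underlie standard points.

If $\beta\in\Sigma\cap\orb$, Lemma \ref{lem-hecke} shows that the order of $f_n$ along every component over $Z_\beta$ is at least a fixed positive multiple of $\chi(s_0)^n$. If $\beta\in\Sigma\setminus\orb$, apply the same lemma to the orbit of $\beta$. The element $s_0$ preserves the heights of its standard points, so the orders of $f_n$ over $Z_\beta$ are bounded below independently of $n$.

By (S1), every connected component of $S$ contains a divisor over $Z_\alpha$. Take a component on which $f_n$ is nonzero, and normalize its closure in the compactification (S5). For $n$ large, the divisor of $f_n$ on this projective variety has positive degree. This is impossible, since a multiple of it is principal. This proves Proposition \ref{prop-poisson}, and with it Theorem \ref{thm-max}.\qed

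\end{document}
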